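# Boundedness and decay for Maxwell fields on Kerr in the full range |a| ≤ M, without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Maxwell fields on the Kerr exterior have bounded degenerate energy and decay to a Coulomb field away from the event horizon, with constants uniform in $|a|\le M$. No symmetry is assumed. Benomio and Teixeira da Costa obtained such a statement for a fixed azimuthal mode, conditionally on a conjecture for the Teukolsky equation. We prove the conjectured estimates, remove the restriction to a fixed mode, and improve the energy decay rate from $\tau^{-1+\epsilon}$ to $\tau^{-2+\epsilon}$. The proof also covers scalar waves and the spin $\pm2$ Teukolsky equations.

## 1. Introduction

### 1.1 Previous results

For $|a|<M$, boundedness and decay are due to Dafermos, Rodnianski and Shlapentokh-Rothman [DRS] for scalar waves, and to Shlapentokh-Rothman and Teixeira da Costa [ST] for the Teukolsky equation. Benomio and Teixeira da Costa [BT] treat the full Maxwell system. Sharper rates are in [Ma, Mi], and nonlinear stability is treated in [H2, Sz]. None of these decay results is uniform as $|a|\to M$.

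For $|a|=M$ the best results are the following.

- Aretakis [A] proved decay for axisymmetric scalar waves; see also [GW].
- Teixeira da Costa [T] proved mode stability away from the threshold frequencies.
- For a fixed azimuthal mode, Casals, Gralla and Zimmerman [CGZ, GZ] predicted the late-time rates. Gajic [G1] proved instabilities and conditional asymptotics for scalar waves.
- For Maxwell fields, [BT, Theorems 1.2 and 5.9] gives boundedness and $\tau^{-1+\epsilon}$ decay of a degenerate energy for a fixed azimuthal mode, assuming [BT, Conjecture 5.6]. Summing over the modes is described there as a major open problem, even for scalar waves.

Recent work treats charged scalar fields on Reissner–Nordström [G2] and scalar waves on strongly charged extremal Kerr–Newman [FGW]. I know of no unconditional boundedness or decay theorem on extremal Kerr outside axisymmetry.

### 1.2 Results

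Set $M=1$, $\kappa=\sqrt{1-a^2}$, $r_\pm=1\pm\kappa$ and $\Delta=(r-1)^2-\kappa^2$. In ingoing Kerr coordinates $(v,r,\theta,\varphi)$ let $T=\partial_v$ and $Z=\partial_\varphi$. The Killing field $\mathcal K=2r_+T+aZ$ generates the horizon.

Let $s\in\{0,\pm1,\pm2\}$, and let $\Psi$ be $\Delta^s$ times the Teukolsky variable of the Kinnersley frame. The Teukolsky equation is

$$\Delta\partial_r^2\Psi+\big[(1-s)\Delta'+2(r^2+a^2)T+2aZ\big]\partial_r\Psi+\big[2(1-2s)rT+s(s-1)-\mathcal A\big]\Psi=0,\tag{1}$$

$$\mathcal A=-\frac1{\sin\theta}\partial_\theta\sin\theta\,\partial_\theta+\frac{(s\cos\theta-iZ)^2}{\sin^2\theta}+s^2-a^2\sin^2\theta\,T^2-2aTZ+2ias\cos\theta\,T.$$

As in [P], put $h=r+2\log r$, $\tau=v-2h$, $z=1/r$ and $\psi=r\Psi$. We take $\partial_z$ at fixed $\tau$ and $\partial_r$ at fixed $v$. Then $\psi$ solves a wave equation with smooth coefficients on $\mathbb R_\tau\times\mathcal S$, where $\mathcal S=[0,1/r_+]_z\times S^2$.

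The boundaries are the future horizon and future null infinity. The slices are uniformly spacelike, since the principal symbol at $d\tau$ is $-8(1+2z)(2-a^2z)+a^2\sin^2\theta\le-7$. Smooth spin-weighted data on $\mathcal S$ therefore give a unique smooth solution for $\tau\ge0$, with finite-time estimates uniform in $a$. We always take such data, and set

$$\mathcal D_N=\|(\psi,T\psi)|_{\tau=0}\|_{H^N(\mathcal S)}.$$

The data need not vanish at either boundary.

Let $\langle\tau\rangle=1+|\tau|$, and let $\nabla$ be the covariant derivative on the unit sphere. Write $\phi\in\mathcal O(\alpha,\beta)$ if, for all $\epsilon>0$ and all integers $p,p',j,l\ge0$,

$$|\mathcal K^pT^{p'}\partial_z^j\nabla^l\phi|\le \frac{C\,\mathcal D_N\,\langle\tau\rangle^{-1+\epsilon}}{\big(1-z+\langle\tau\rangle^{-1}\big)^{(j-p+\alpha+\frac12)_+}\big(z+\langle\tau\rangle^{-1}\big)^{(j-p'+\beta+\frac12)_+}}\tag{2}$$

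for $\tau\ge0$. Here and in the theorems, $C$ and $N$ depend only on $\epsilon$ and the number of derivatives. In particular they are independent of $a$.

**Theorem 1 (Teukolsky).** Let $|a|\le1$ and $s\in\{0,\pm1,\pm2\}$. Every solution satisfies $\psi\in\mathcal O(-s,s)$. If $s=1$, then also $|T^p\nabla^l\psi|\le C\mathcal D_N\langle\tau\rangle^{-3/2+\epsilon}$ on the horizon.

For a smooth Maxwell field $F$ with Kinnersley components $\phi_0,\phi_1,\phi_2$, put $\zeta=1-iaz\cos\theta$ and

$$\psi_1=r\Delta\phi_0,\qquad \psi_0=\sqrt2\,r^2\zeta^2\phi_1,\qquad \psi_{-1}=2r^3\zeta^2\phi_2/\Delta .$$

Then $z\psi_{\pm1}$ solve (1) with $s=\pm1$. Assume that the data of $\psi_{\pm1}$ are smooth on $\mathcal S$, and let $\mathcal D_N$ be the sum of their norms. The Coulomb field $F_Q$, $Q\in\mathbb C$, has $\psi_{\pm1}=0$ and $\psi_0=Q$. The degenerate energy is

$$\mathcal E[F](\tau)=\int_{\mathcal S}\big(z^2|\psi_1|^2+|\psi_0|^2+(1-z)^2|\psi_{-1}|^2\big)\,dz\,d\Omega .$$

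**Theorem 2 (Maxwell).** Let $|a|\le1$, and let $Q$ be the conserved complex charge of $F$. Then

$$\psi_1\in\mathcal O(-1,1),\qquad \psi_0-Q\in\mathcal O(0,0),\qquad \psi_{-1}\in\mathcal O(1,-1),$$

$$\mathcal E[F](\tau)\le C(|Q|^2+\mathcal D_N^2),\qquad \mathcal E[F-F_Q](\tau)\le C\mathcal D_N^2\langle\tau\rangle^{-2+\epsilon}.$$

In particular $F-F_Q$ and its derivatives decay like $\tau^{-1+\epsilon}$ for $r$ in compact subsets of $(1,\infty)$. On the horizon,

$$\langle\tau\rangle^{3/2}|\psi_1|+\langle\tau\rangle^{1/2}|\psi_0-Q|+\langle\tau\rangle^{-1/2}|\psi_{-1}|\le C\mathcal D_N\langle\tau\rangle^{\epsilon}.$$

Up to $\epsilon$, these are the rates predicted in [CGZ, GZ] for $|a|=1$; no lower bounds are claimed here. The estimates lose derivatives, as the conjecture of [BT] allows. For a fixed $|a|<1$ they do not replace the loss-free boundedness theorem of [BT].

### 1.3 Method

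We prove a real-frequency resolvent estimate that is uniform in $|a|<1$. It loses only powers of the frequencies and of the logarithm of the distance to the thresholds. The extremal case follows by a limit.

Several ingredients come from earlier work:

- The conserved flux and the matching of special functions go back to [SC, TP].
- The barrier in §6.3 is a scale-invariant form of the fact, central to [DRS], that superradiant frequencies are not trapped.
- Deriving decay from conormal regularity of the resolvent follows [H1].

## 2. The radial equation

For $\omega\in\mathbb R$ and $m\in\mathbb Z$, replace $T,Z$ by $-i\omega,im$. Then $\mathcal A$ becomes a self-adjoint operator $\mathcal A(\omega)$ with potential

$$\Big(\frac{m+s\cos\theta}{\sin\theta}-a\omega\sin\theta\Big)^2+4as\omega\cos\theta+s^2 .$$

Label its eigenvalues $\Lambda$ increasingly by $\ell\ge\max(|m|,|s|)$, and set $\lambda=2+|\omega|+\ell$. By min–max, $\Lambda$ is locally Lipschitz in $a\omega$, and

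$$|\Lambda-\ell(\ell+1)|\le C\lambda|\omega|,\qquad \Lambda\ge(|m|-|a\omega|)_+^2-C\lambda.\tag{3}$$

Constants are independent of $a,\omega,m,\ell$, and we absorb them into powers $\lambda^C$.

Let $x=r-r_+$, $k=2r_+\omega-am$ and $K=(r^2+a^2)\omega-am=k+\omega x(r+r_+)$. The radial part $u$ of $\Psi$ is acted on by

$$\mathcal T_s=\Delta\partial_r^2+\big((1-s)\Delta'-2iK\big)\partial_r+(2s-1)iK'+s(s-1)-\Lambda.\tag{4}$$

The radial part $U$ of $\psi$ is given by $u=ze^{2i\omega h}U$. Conjugating (4) by this factor gives

$$P=D\partial_z^2+\big(\partial_zD+2sz(1-z)-2i\omega+iz^2p_1\big)\partial_z+s(s+1)-\Lambda+p_0,\qquad D=z^4\Delta.\tag{5}$$

Here $p_0,p_1$ are polynomials in $z$. The coefficients of $p_1$ are real and $O(\lambda)$. Those of $p_0$ are $O(\lambda^2)$, and $|p_0|\le C\lambda(|\omega|+z)$.

If $k\ne0$, the homogeneous solutions smooth at $r_+$ are the multiples of one solution $u_H$, with $u_H(r_+)=1$. If $\omega\neq0$, those with $U$ smooth at $z=0$ are the multiples of one solution $u_I$, with $U(0)=1$. A second solution has $U=z^{-2s}e^{-2i\omega h}$ times a smooth function that is nonzero at $z=0$.

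We use three known results.

**(M) Mode stability** [T, Theorems 1.1 and 1.2]. If $|a|\le1$, $\omega\ne0$ is real and $(\kappa,k)\ne(0,0)$, then $PU=0$ has no nonzero solution in $C^\infty[0,1/r_+]$.

**(TS) Teukolsky–Starobinsky identities** [TP, C, CT]. Let $n=|s|$. The operators

$$S_+=\partial_r^{2n},\qquad S_-=\Delta^n(\partial_r-2iK/\Delta)^{2n}\Delta^n$$

map $\ker\mathcal T_{\pm n}$ to $\ker\mathcal T_{\mp n}$. On these kernels $S_\mp S_\pm$ is a constant $\mathfrak C$, and $\mathfrak C=\Lambda^{2n}+O(\lambda^{4n-2})$. For real $\omega$ and an eigenvalue $\Lambda$, we have $\mathfrak C\ge0$.

**(S) Sub-extremal decay** [ST; for $s=\pm1$ see also BT, Theorem 7.1]. For each fixed $|a|<1$, the non-degenerate energies of all orders decay like $\tau^{-2+\epsilon}$. We use only two qualitative consequences:

- All derivatives of $\psi$ are square integrable on $\{\tau\ge0,\ r\le R\}$, for each $R$.
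- The function $z\partial_z(z^{2s}\psi)$ if $s\ge0$, or $z\partial_z^{1+|s|}\psi$ if $s<0$, lies in $L^2(d\tau\,dz\,d\Omega)$.

Define

$$\sigma_H=\min(1,\kappa+|k|),\qquad\sigma_I=\min(1,|\omega|),\qquad\mu=\lambda+|\log\sigma_H|+|\log\sigma_I|,$$

$$\rho_H=1-z+\sigma_H,\qquad\rho_I=z+\sigma_I,\qquad\|U\|_n=\max_{j\le n}\sup_z\ \rho_H^{\,j-s+\frac12}\rho_I^{\,j+s+\frac12}|\partial_z^jU| .$$

Let $[U]_n$ be the same norm with both exponents replaced by their positive parts.

**Proposition 3.** For every $n$ there is $N$ such that, for all $|a|<1$, $\omega\ne0$, $m$, $\ell$ and $U\in C^\infty[0,1/r_+]$,

$$\|U\|_n\le\mu^N\|PU\|_N,\qquad [U]_n\le\mu^N[PU]_N .$$

Sections 3–6 prove this proposition.

## 3. The two ends

We treat both ends together with the following notation, where $c>0$ is small and fixed.

| End | Variable $y$ | $y_0$ | Unknown $w$ | $s'$ | $k'$ | $\sigma$ |
|---|---|---|---|---|---|---|
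| Horizon | $r-1\in[\kappa,2]$ | $\kappa$ | $u$ | $s$ | $k$ | $\sigma_H$ |
| Infinity | $z\in[0,c]$ | $0$ | $U$ | $-s$ | $\omega$ | $\sigma_I$ |

Write $f$ for the right-hand side in either chart. Passing between $u$ and $U$ changes norms by at most $\lambda^C$. Differentiating (4) or (5) $j$ times gives

$$Aw^{(j+2)}+B_jw^{(j+1)}+I_jw^{(j)}=f^{(j)}+\sum_{i<j}O(\lambda^2)w^{(i)}.\tag{6}$$

Here $0\le A\le y^2$, $A(y_0)=0$, $I_j=O(\lambda^2)$ and $\operatorname{Im}B_j=-2k'+O(\lambda(y-y_0))$. Also $\operatorname{Re}B_j=2(j+1-s')y$, with an error $O((j+1)y^2)$ at infinity only.

On an interval $[y_0,y_1]$ put $N_j=\sup\,(y+\sigma)^{j-s'+1/2}|w^{(j)}|$.

**Lemma 4.** (a) $\|U\|_n\le\lambda^C(\|U\|_0+\|PU\|_C)$, with $C=C(n)$.

(b) There is a fixed $C_0\ge2$ such that every smooth solution on the *cap* $y_0\le y\le y_1:=y_0+\lambda^{-C_0}\sigma$ satisfies

$$N_0+N_1\le\lambda^C\big(\sigma^{\frac12-s'}(|w|+\sigma|w'|)(y_1)+\|f\|_C\big).\tag{7}$$

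If $|k'|\ge\sigma/2$, it also satisfies

$$N_0+N_1\le\lambda^C\big(\sigma^{\frac12-s'}|w(y_0)|+\|f\|_C\big).\tag{8}$$

*Proof.* We first show, for any $y_1$ and with $C$ independent of $y_1$, that

$$N_n\le\lambda^C(N_0+N_1+N_2+\|f\|_C).\tag{9}$$

It suffices to bound in this way each quantity $(y+\sigma)^{1/2}\sigma^ey^p|w^{(j)}|$, where $e,p\ge0$ are integers and $e+p\ge j-s'$. For $j\le2$ this is immediate.

For $e=0$ we use induction on $j$. Let $j\ge2$, $v=w^{(j+1)}$ and $\phi=(y+\sigma)^{1/2}y^{j+1-s'}$. At a positive maximum of $\phi|v|$, either $A=0$ or $(\phi|v|)'\ge0$. In both cases $A|v|'\ge-(j+\frac32-s')y|v|$. Multiply (6) by $\bar v/|v|$ and take real parts. Since $j\ge s'$, at that point

$$\tfrac14y|v|\le|f^{(j)}|+C\lambda^2\sum_{i\le j}|w^{(i)}| .$$

Multiplying by $\phi/y$ closes the induction.

Next, (6) and $\sigma\le|k'|+y$ give

$$\sigma|w^{(j+1)}|\lesssim y^2|w^{(j+2)}|+\lambda y|w^{(j+1)}|+\lambda^2\sum_{i\le j}|w^{(i)}|+|f^{(j)}| .$$

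This reduces $e$ to $e-1$, and (9) follows.

For (a), use (9) in the two charts and the regular ODE between them. Then absorb with $\|U\|_2\le\eta\|U\|_3+C\eta^{-2}\|U\|_0$. This is the usual interpolation inequality on intervals of length comparable to $\rho_H\rho_I$.

For (b), note that $y+\sigma\asymp\sigma$ on the cap. For any point $y'$ of the cap,

$$N_j\lesssim\sigma^{j-s'+1/2}|w^{(j)}(y')|+\lambda^{-C_0}N_{j+1}.$$

For large $C_0$, (9) with $n=3$ therefore gives

$$N_0+N_1+N_2\lesssim\sum_{j\le2}\sigma^{j-s'+1/2}|w^{(j)}(y')|+\|f\|_C .$$

Take $y'=y_1$ and solve the equation for $w''$, using $A(y_1)\gtrsim\lambda^{-2C_0}\sigma^2$ and $|B_0|\lesssim\lambda\sigma$. This gives (7). Take $y'=y_0$ and solve (6) for $w'$ and $w''$, using $|B_j(y_0)|\ge\sigma$. This gives (8). ∎

**The first estimate of Proposition 3 implies the second.** We have $[\,\cdot\,]_n\lesssim\|\cdot\|_n$. The norms differ only at an end with $s'\in\{1,2\}$. Fix a large $C_1$. If $\sigma\ge\lambda^{-C_1}$ at that end, they are equivalent up to $\lambda^C$.

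Otherwise let $\chi$ be a fixed cutoff to that end. We seek a polynomial $\pi$ of degree less than $s'$ such that the source of $w-\chi\pi$ vanishes to order $s'$ at $y_0$. By (6) this is a linear system of size $s'$, with diagonal entries

$$I_j(y_0)=(j-s')(j-s'+1)-\Lambda+O(\lambda|\omega|),\qquad 0\le j<s' .$$

If $\lambda|\omega|$ is small, then $|I_j(y_0)|\ge1$ by (3) and $\ell\ge s'$. If it is not small, the end is the horizon, and $|\operatorname{Im}I_j(y_0)|\ge2|\omega|\gtrsim1/\lambda$. When $s'=2$, the product of the off-diagonal entries is $O(\sigma\lambda^2)$.

So $\pi$ exists, with coefficients at most $\lambda^C[f]_1$. Integrating from $y_0$ shows that the new source has $\|\cdot\|_N$ norm at most $\lambda^C[f]_N$ for $N\geq2$. Apply the first estimate to $w-\chi\pi$.

## 4. Setting up the contradiction

By Lemma 4(a), it remains to prove $\|U\|_0\le\mu^N\|PU\|_N$ for some $N$. Suppose this fails. Then there is a sequence of parameters and functions, indexed by $N$, with

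$$\|U\|_0=1,\qquad\|f\|_N\le\mu^{-N},\qquad f=PU.$$

Call a quantity *negligible*, written "negl", if its product with every fixed power of $\mu$ tends to zero. For each $n$, $\|f\|_n$ is negligible and $\|U\|_n\le\lambda^C$. We pass to subsequences freely. Complex conjugation replaces $(\omega,m)$ by $(-\omega,-m)$ and preserves $\Lambda$, so we assume $\omega>0$.

Define $t>0$ by $r-1=\kappa\cosh t$. Then $\sqrt\Delta=\kappa\sinh t$ and $dt=dr/\sqrt\Delta$. A dot denotes $\partial_t$. Put

$$g=K/\sqrt\Delta,\qquad E=\Lambda+\tfrac14,\qquad Y=\Delta^{\frac14-\frac s2}e^{-i\int g\,dt}\,u .$$

We have $\dot g=2\omega r-g\coth t$. In terms of $Y$, the first two terms of (4) become $(\partial_t-\beta)(\partial_t+\beta)$, with $\beta=ig+(s-\frac12)\coth t$. Hence

$$\ddot Y+VY=G,\qquad V=g^2-E+2is\dot g+(\tfrac14-s^2)\operatorname{csch}^2t.\tag{10}$$

Let $\mathcal R=[t_0,t_1]$ be the interval between the two caps. Its length is at most $C\mu$. On $\mathcal R$, the functions $g$, $\omega r$, $\coth t$ and their derivatives of any fixed order are bounded by $\lambda^C$.

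Write $|\vec Y|=|Y|+|\dot Y|$. We have $|Y|=(z\sqrt\Delta)^{1/2-s}z^{1/2+s}|U|$. Thus on $\mathcal R$ the quantity $|\vec Y|$ is comparable, up to $\lambda^C$, to the pointwise expression defining $\|U\|_1$. Also $\sup_{\mathcal R}|G|$ is negligible.

We may assume that $\lambda$ is bounded (§5) or tends to infinity (§6).

## 5. Bounded frequencies

**Lemma 5.** Let $\hat\kappa\ge0$ and $\hat k\in\mathbb R$ be not both zero, and let $\nu\in[0,\infty)\cup i(0,\infty)$. Suppose that either $q>0$, or $q=0$ and $\nu\ge|s'|+\frac12$. Put $e_\pm=\frac12-s'-iq\pm\nu$. Let $w\not\equiv0$ be smooth on $[0,\infty)$ and solve

$$X(X+2\hat\kappa)w''+\big[2(1-s')(X+\hat\kappa)-2i(\hat k+qX)\big]w'+e_+e_-w=0.\tag{11}$$

(a) If $\nu$ is real, $X^{1/2-s'}w$ is unbounded as $X\to\infty$.

(b) If $\nu=i\delta$, there is a differentiable expansion $X^{1/2-s'-iq}w=d_+X^{i\delta}+d_-X^{-i\delta}+O(1/X)$, with $d_\pm\neq0$ and

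$$|d_+/d_-|\le e^{\pi\delta}\,|\Gamma(e_-)/\Gamma(e_+)| .$$

*Proof.* We use the connection formulas in [DLMF, §§13.2, 15.8].

Suppose $\hat\kappa>0$. The smooth solutions form a line. When $\hat k=0$ and $s'>0$, this follows from the Frobenius recursion and the fact that $(j+e_+)(j+e_-)\ne0$ for $0\le j<s'$. The line is spanned by the regularized hypergeometric function $\mathbf F(e_+,e_-;1-s'-i\hat k/\hat\kappa;-X/2\hat\kappa)$. At infinity, the coefficient of $(X/2\hat\kappa)^{-e_\mp}$ is

$$\frac{\Gamma(\pm2\nu)}{\Gamma(e_\pm)\,\Gamma(\frac12\pm\nu+i\eta)},\qquad \eta=q-\hat k/\hat\kappa .$$

Suppose $\hat\kappa=0$. The smooth solutions are spanned by $\xi^{e_+}\mathsf U(e_+,1+2\nu,\xi)$, where $\xi=-2i\hat k/X$ and $\mathsf U$ is Tricomi's function. The coefficient of $\xi^{e_\mp}$ is $\Gamma(\pm2\nu)/\Gamma(e_\pm)$.

For $\nu>0$ only the upper signs are needed, and they give the leading term. For $\nu=0$ the factor $\Gamma(2\nu)$ is replaced by $\log X$. The hypotheses make the leading coefficient nonzero, which proves (a).

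For (b), use $|\Gamma(\frac12+iy)|^2=\pi/\cosh\pi y$. The ratio $|d_+/d_-|$ equals $|\Gamma(e_-)/\Gamma(e_+)|$ times

$$\Big(\frac{\cosh\pi(\eta+\delta)}{\cosh\pi(\eta-\delta)}\Big)^{1/2}\quad(\hat\kappa>0),\qquad e^{-\pi\delta\operatorname{sgn}\hat k}\quad(\hat\kappa=0).$$

Both factors are at most $e^{\pi\delta}$. ∎

Now suppose $\lambda$ is bounded. We may fix $m,\ell$ and assume that $a,\omega,E$ converge to $a_*,\omega_*,E_*$. Put $q=2\omega_*$ and $\nu^2=E_*-q^2$. If $q=0$, then $\nu=\ell+\frac12$. Call an end *degenerate* if its $\sigma$ tends to zero.

All the norms $\|U\|_n$ are bounded, so we can extract two kinds of limits.

- The *outer limit* $U_*$ of $U$ solves the limiting homogeneous equation. It is smooth at each nondegenerate end. The corresponding $Y_*$ is bounded near each degenerate end.
- At a degenerate end, $\sigma^{1/2-s'}w(y_0+\sigma X)$ converges in $C^\infty_{\rm loc}[0,\infty)$ to an *inner limit*. By (4) and (5), this solves (11) with $(\hat\kappa,\hat k)=\lim(y_0,k')/\sigma$. It is $O(X^{s'-1/2})$ at infinity.

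Between the two limits lies a *neck*: the interval $\sigma_H\le x\le1$ at the horizon, or $\sigma_I\le z\le\frac13$ at infinity.

At a degenerate horizon, $|\omega-\omega_*|+|E-E_*|=O(\sigma_H)$. Hence $V+\nu^2=O(x+\sigma_H/x)$ on the neck. At a degenerate infinity, $V+\nu^2=O(z+\sigma_I/z)$. In both cases

$$|V+\nu^2|\le Ce^{-\operatorname{dist}(t)},\tag{12}$$

where $\operatorname{dist}(t)$ is the distance in $t$ to the endpoints of the neck.

If only the horizon is degenerate, then $q>0$, and the limiting potential is $-\nu^2+q(q+is)x+q^2x^2/4$, with $dt=dx/x$. Smoothness at $z=0$ makes $Y_*$ a multiple of $x^{-1/2}W_{iq-s,\nu}(-iqx)$, where $W$ is Whittaker's function. As $x\to0$, the coefficient of $(-iqx)^{\mp\nu}$ is proportional to

$$\Gamma(\pm2\nu)\big/\Gamma(\tfrac12+s-iq\pm\nu),\tag{13}$$

with the same conventions for real $\nu$ as above [DLMF, §13.14].

**Case 1: no end is degenerate, or $\nu$ is real.** Any inner limit vanishes by Lemma 5(a). The outer limit also vanishes:

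- If no end is degenerate, use (M).
- If only infinity is degenerate, the limit of (4) is (11) with $q=0$. Use Lemma 5(a).
- If only the horizon is degenerate, (13) shows that a nonzero $Y_*$ is unbounded as $x\to0$.
- If both are degenerate, then $m=0$, and $Y_*$ is a combination of $x^{\pm(\ell+1/2)}$ that is bounded on $(0,\infty)$.

Thus the weighted size of $U$ tends to zero off the necks, and within any bounded distance of their endpoints. On a neck, the Dirichlet Green function of $-\partial_t^2+\nu^2$ is at most $\operatorname{dist}(t)$. By (12),

$$\sup|Y|\le o(1)+\int\operatorname{dist}(t)\big(Ce^{-\operatorname{dist}(t)}|Y|+|G|\big)dt .$$

The right side tends to zero by dominated convergence and the negligibility of $G$. This contradicts $\|U\|_0=1$.

**Case 2: an end is degenerate and $\nu=i\delta$, $\delta>0$.** Then $q>0$, so only the horizon is degenerate. Write $Y_*=c_+x^{i\delta}+c_-x^{-i\delta}+O(x)$, and let $d_\pm$ be the coefficients of the inner limit.

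By (10) and (12), each of $|\dot Y\pm i\delta Y|$ varies by at most $C/R+o(1)$ on $R\sigma_H\le x\le1/R$. Pass to the limit and then let $R\to\infty$. This gives $|c_\pm|=|d_\pm|$.

If these numbers are nonzero, then (13) and Lemma 5(b) give

$$1=\frac{|c_+/c_-|}{|d_+/d_-|}\ge\frac{|\Gamma(\frac12+s-iq+i\delta)\,\Gamma(\frac12-s-iq+i\delta)|}{|\Gamma(\frac12+s-iq-i\delta)\,\Gamma(\frac12-s-iq-i\delta)|}=\frac{\cosh\pi(q+\delta)}{\cosh\pi(q-\delta)}>1 .$$

Here we used $|(-iq)^{2i\delta}|=e^{\pi\delta}$ and the reflection formula. So both limits vanish. The bound on the variation of $|\dot Y\pm i\delta Y|$ then shows that $Y\to0$ uniformly on the neck. This again contradicts $\|U\|_0=1$.

## 6. Unbounded frequencies

Let $\lambda\to\infty$. It suffices to show that $\sup_{\mathcal R}|Y|$ is negligible. Then $\dot Y$ is negligible by (10), and the caps are handled by (7), contradicting $\|U\|_0=1$.

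### 6.1 Flux, propagation and convexity

Put $b_H=\sigma_H^{1/2-s}|u(r_+)|$ and $b_I=\sigma_I^{1/2+s}|U(0)|$.

**Lemma 6.** There is a real function $J$ on $\mathcal R$ with $|J|\le\lambda^C|\vec Y|^2$ such that, uniformly on $\mathcal R$,

$$J=\gamma_Ib_I^2+\text{negl},\qquad\text{and, if }|k|\ge2\kappa,\qquad J=-\operatorname{sgn}(k)\,\gamma_Hb_H^2+\text{negl}.$$

Both coefficients are at least $\lambda^{-C}\min(1,\mathfrak C)$. Moreover $\gamma_I\ge\lambda^{-C}$ if $s\ge0$, and $\gamma_H\ge\lambda^{-C}$ if $s\le0$.

*Proof.* Let $n=|s|$ and $u_\pm\in\ker\mathcal T_{\pm n}$. By (10), the Wronskian

$$\mathcal W(u_+,u_-)=\dot Y_+\bar Y_--Y_+\dot{\bar Y}_-=\Delta(u_+'\bar u_--u_+\bar u_-')-(n\Delta'+2iK)u_+\bar u_-$$

is constant. If both solutions are smooth at the horizon, it equals $-(2n\kappa+2ik)u_+\bar u_-(r_+)$. If both $U_\pm$ are smooth at infinity, it equals $2i\omega U_+\bar U_-(0)$.

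For homogeneous solutions define $J[u]=(-1)^n\operatorname{Im}\mathcal W(u,S_+u)$ if $s\ge0$, and $J[u]=(-1)^n\operatorname{Im}\mathcal W(S_-u,u)$ if $s<0$.

The operator $S_-$ is a product of the operators $\Delta\partial_r+j\Delta'-2iK$, for $1-n\le j\le n$. So $S_\pm$ preserve smoothness at the horizon. They also preserve the factor $e^{2i\omega h}$ that singles out $u_I$. The operator $S_-$ multiplies $u(r_+)$ by $\prod_{j=1-n}^n(2j\kappa-2ik)$, and $S_+$ multiplies $U(0)$ by $(2i\omega)^{2n}$. The other two boundary factors follow from $S_\mp S_\pm=\mathfrak C$. With $\Pi_n=\prod_{j=1}^n(4j^2\kappa^2+4k^2)$, we obtain:

| | $s>0$ | $s=0$ | $s<0$ |
|---|---|---|---|
| $J[u_H]$ | $-\mathfrak C/(2k\Pi_{n-1})$ | $-2k$ | $-2k\Pi_n$ |
| $J[u_I]$ | $(2\omega)^{2n+1}$ | $2\omega$ | $\mathfrak C(2\omega)^{1-2n}$ |

Set $\gamma_H=\sigma_H^{2s-1}|J[u_H]|$ and $\gamma_I=\sigma_I^{-2s-1}J[u_I]$. These satisfy the stated bounds.

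In terms of $Y$, each first-order factor of $S_\pm$ has the form $\partial_t\pm ig+c\coth t$. Eliminate higher derivatives using the homogeneous equation. Then $J$ becomes a Hermitian form in $(Y,\dot Y)(t)$, with coefficients at most $\lambda^C$ on $\mathcal R$.

Evaluate this form on our inhomogeneous solution. Then $|\dot J|\le\lambda^C|\vec Y||G|$, so $J$ is constant up to a negligible error. Finally apply (8) to $u-U(0)u_I$ and, if $|k|\ge2\kappa$, to $u-u(r_+)u_H$. This identifies $J(t_1)$ and $J(t_0)$. ∎

**Lemma 7.** Suppose $\operatorname{Re}V\ge0$ on an interval $I\subset\mathcal R$. Suppose also that $E\ge1$, or that $g^2\ge2|E|+1$ on $I$. Then for $t,t'\in I$,

$$|\vec Y(t)|\le(\lambda+|I|)^C\big(|\vec Y(t')|+\sup|G|\big).$$

*Proof.* Let $\eta^2=\operatorname{csch}^2t+(1+|I|)^{-2}$ and $w=g^2-E+\eta^2$. Since $g^2-E\ge-\frac14\operatorname{csch}^2t$, we have $w\ge\frac34\eta^2$ and $w\ge|g^2-E|$. The energy $e=|\dot Y|^2+w|Y|^2$ satisfies

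$$|\dot e|\le C\Big(\frac{|\dot w|}w+\eta+\frac{|\dot g|}{\sqrt{|g^2-E|}}\Big)e+2|G|\sqrt e .$$

The functions $w$ and $g^2$ are rational in $r$, of bounded degree. So $w$ and $g$ have a bounded number of intervals of monotonicity. Each term in the bracket therefore has integral at most $C\log(\lambda+|I|)$. Apply Grönwall's inequality. ∎

By (10) and Kato's inequality, in the sense of distributions,

$$\partial_t^2|Y|\ge-(\operatorname{Re}V)|Y|-|G|.\tag{14}$$

On a subinterval of $\mathcal R$ where $\operatorname{Re}V\le0$, the function $|Y|$ is therefore bounded by its endpoint values, up to a negligible error.

If $|k|\ge2\kappa$, there is at most one barrier. Indeed,

$$\Delta\operatorname{Re}V=K^2+(\tfrac14-s^2)\kappa^2-E\Delta$$

is a quartic in $r$ with no cubic term, and it is positive at $r_+$ and at infinity. Its roots sum to zero, so it has zero or two roots in $(r_+,\infty)$. Thus $\{\operatorname{Re}V<0\}$ is an interval, possibly empty.

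### 6.2 The cases controlled by the flux

By (3), we may assume that $E/\lambda^2$ converges to a nonnegative limit.

**The limit is zero.** Then (3) gives $\omega\gtrsim\lambda$ and $|m|\le|a|\omega+o(\lambda)$. Hence $K\ge\omega r^2/2$. It follows that $k\ge2\kappa$, that $g^2\ge2|E|+1$, and that $\operatorname{Re}V>0$ everywhere.

By Lemma 6, $\gamma_Hb_H^2+\gamma_Ib_I^2$ is negligible. Since $\mathfrak C\ge0$, at least one of $b_H,b_I$ is negligible. By (8), $\vec Y$ is negligible at the corresponding endpoint of $\mathcal R$. Lemma 7 extends this to all of $\mathcal R$.

From now on $E\gtrsim\lambda^2$, so $\mathfrak C\ge1$.

**The case $k\ge2\kappa$.** Both $b_H$ and $b_I$ are negligible by Lemma 6. So are $\vec Y(t_0)$ and $\vec Y(t_1)$, by (8). Apply Lemma 7 on each side of the barrier, and (14) inside it.

### 6.3 The case $k<2\kappa$

This case contains all superradiant frequencies. We will gain a factor $e^{-c\lambda}$ from a barrier. That factor cannot absorb powers of $|\log\sigma_H|$, so the losses it has to absorb must be powers of $\lambda$ alone.

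**Step 1: a barrier of fixed width.** Write

$$g=g_1+\frac k\kappa\operatorname{csch}t,\qquad g_1=\omega(r+r_+)\tanh\frac t2 .$$

If $|k|<2\kappa$, put $t_c=0$. If $k\le-2\kappa$, then $g$ is increasing, and we let $t_c$ be its zero. In that case $\omega r\le|m|$ at $t_c$, and for $t\ge t_c$ we have $\dot r\le r$ and $0\le\dot g\le2\omega r$.

In both cases, for a small fixed $c_0>0$ and large $\lambda$,

$$|g|\le\tfrac12\sqrt E\quad\text{and}\quad\operatorname{Re}V\le-\tfrac12E\qquad\text{on }\mathcal B=[t_c+c_0,\ t_c+7c_0].$$

On $\mathcal B$ we have $x\gtrsim\sigma_H/\lambda$ and $z\gtrsim\sigma_I/\lambda$. For $k\le-2\kappa$, the first bound follows from $\omega x(r+r_+)=|k|$ at $t_c$. Thus $\mathcal B\subset\mathcal R$.

Let $t_*$ be the midpoint of $\mathcal B$, and put $b=|\vec Y(t_*)|$. Let $[t_2,t_3]\supset\mathcal B$ be the maximal subinterval of $\mathcal R$ on which $\operatorname{Re}V\le0$. Steps 2–4 prove

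$$|\dot Y(t_2)|+|\dot Y(t_3)|\le\lambda^Cb+\text{negl}.\tag{15}$$

**Step 2: the right side.** Lemma 6 at $t_*$ and (8) give $b_I+|\vec Y(t_1)|\le\lambda^Cb+\text{negl}$. This suffices if $t_3=t_1$.

Otherwise $\operatorname{Re}V(t_3)=0$. Since $g(t_3)\ge-C$, both $g(t_3)$ and $g_1(t_3)$ are $\gtrsim\lambda$. We have $\dot g_1\ge g_1\operatorname{csch}t$ and $k/\kappa<2$. Hence $\dot g\gtrsim\lambda\operatorname{csch}t$ for $t\ge t_3$.

It follows that $w=\operatorname{Re}V$ satisfies $\dot w\ge g\dot g>0$ and $g^2\ge w+1$ there. For $e=|\dot Y|^2+w|Y|^2$, dropping the positive term $\dot w|Y|^2$ gives

$$\dot e\ge-4\dot g\,w^{-1/2}e-2|G|\sqrt e,\qquad \int_{t_3}^{t_1}\frac{\dot g\,dt}{\sqrt w}\le\int_0^{\lambda^C}\frac{dw}{\sqrt{w(w+1)}}\le C\log\lambda .$$

Integrating backwards from $t_1$ proves (15) at $t_3$, whatever the length of $[t_3,t_1]$.

**Step 3: the left side when $k\le-2\kappa$.** Lemma 6 and (8) give $b_H+|\vec Y(t_0)|\le\lambda^Cb+\text{negl}$. Suppose $t_2>t_0$. Then $\operatorname{Re}V\ge0$ on $[t_0,t_2]$, because there is only one barrier.

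At $t_2$ we have $k/\sqrt\Delta\le g\le\frac12\sqrt E$ and $\operatorname{Re}V=0$. These force $x\le\sqrt\Delta\le|k|\le C\lambda\sigma_H$. So $t_2-t_0\le C\log\lambda$, and Lemma 7 proves (15) at $t_2$.

**Step 4: the left side when $|k|<2\kappa$.** Put

$$X=\frac{Ex}{2\kappa}=E\sinh^2\frac t2,\qquad S=\kappa^{\frac12-s}\max_{0\le t\le t_*}(1+X)^{\frac14-\frac s2}|u| .$$

We claim that $S\le\lambda^Cb+\text{negl}$ along a subsequence. If $S$ is negligible there is nothing to prove. So assume that $S$ is bounded below by a fixed negative power of $\mu$.

In the variable $X$, the coefficients of $E^{-1}\mathcal T_s$ converge in $C^\infty_{\rm loc}[0,\infty)$ to those of

$$X\partial_X^2+\gamma\,\partial_X-1,\qquad\gamma=1-s-i\lim k/\kappa .$$

The functions $\tilde u=\kappa^{1/2-s}u/S$ are bounded by $(1+X)^{s/2-1/4}$, and their sources tend to zero with all derivatives. After $j\ge2$ differentiations, the coefficient of $\tilde u^{(j+1)}$ has real part at least $1$. The maximum argument of Lemma 4, without weights, and interpolation therefore bound $\tilde u$ in $C^\infty_{\rm loc}[0,\infty)$.

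Any limit is a smooth solution of the limiting equation, hence a multiple of the Bessel solution $X^{(1-\gamma)/2}I_{\gamma-1}(2\sqrt X)$. This grows exponentially, so the limit is zero.

On $\{X\ge9,\ t\le t_*\}$ we have $\operatorname{Re}V\le2g_1^2+9\operatorname{csch}^2t-E\le0$, since $c_0$ is small. On this set, the expression defining $S$ is comparable to $E^{1/4-s/2}|Y|$ with absolute constants. Thus (14) gives $S\le o(S)+\lambda^Cb+\text{negl}$, which proves the claim.

The same bound follows for $Y$ on $[t_0,t_*]$, and then for $\dot Y$ by (10). This completes the proof of (15).

**Step 5: conclusion.** Integrating (14) over $[t_2,t_3]$ and using (15) gives $\int_{\mathcal B}|Y|\le\lambda^Cb+\text{negl}$. So $|Y|$ obeys the same bound at one point in the first sixth of $\mathcal B$, and at one point in the last sixth.

Between these points, use (14) to compare $|Y|$ with solutions of $\ddot y=\frac12Ey$. This gives $|Y|\le e^{-c\lambda}\lambda^Cb+\text{negl}$ on the middle third of $\mathcal B$. By (10), the same holds for $\dot Y(t_*)$. Hence

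$$b\le e^{-c\lambda}\lambda^Cb+\text{negl},$$

and $b$ is negligible.

Steps 2–4 and Lemma 7 now show that $Y$ is negligible on $[t_0,t_2]$ and $[t_3,t_1]$. Inequality (14) covers $[t_2,t_3]$. This proves Proposition 3. ∎

## 7. Proof of Theorem 1

First let $|a|<1$. We may treat one azimuthal mode $m$ at a time. All constants below are uniform in $m$, so summation costs only extra derivatives of the data. Powers of $m$ are absorbed in the same way. We suppress the factor $\mathcal D_N$ and allow the arbitrarily small $\epsilon$ to change between lines.

### 7.1 Regularity in frequency

Let $\tilde\psi=\chi(\tau)\psi$, where $\chi$ is smooth, $\chi=0$ for $\tau\le0$ and $\chi=1$ for $\tau\ge1$. By (S), the Fourier transform $U(\omega)=\int e^{i\omega\tau}\tilde\psi\,d\tau$ exists in $L^2$, locally in $r$. It solves $P(\omega)U=f$, where $P(\omega)$ is (5) with $\mathcal A(\omega)$ in place of $\Lambda$. The source $f$ is a Schwartz function of $\omega$ with values in $C^\infty(\mathcal S)$, with bounds uniform in $a$.

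For almost every $\omega$, each spheroidal component $U_\ell$ is smooth at the horizon, by (S). It is also smooth at $z=0$. Indeed, for $\omega\ne0$ the inhomogeneous ODE has a local smooth solution there: solve in formal series, apply Borel's lemma, and remove the flat error by variation of constants from $z=0$. The difference from $U_\ell$ is a homogeneous solution, and (S) excludes the branch $z^{-2s}e^{-2i\omega h}$.

Let $d=\min(1,|\omega|,|k|)$. From now on, $[\,\cdot\,]_n$ uses the $H^n(S^2)$ norm in place of the absolute value. By elliptic regularity, $\|U\|_{H^{2n}(S^2)}^2$ is equivalent to $\sum_\ell\lambda^{4n}|U_\ell|^2$, up to powers of $\langle\omega\rangle$. Summing Proposition 3 over $\ell$ shows that $U(\omega)$ is smooth. It also gives, for every smooth $W$ of azimuthal number $m$,

$$[W]_n\lesssim d^{-\epsilon}\langle\omega\rangle^N[P(\omega)W]_N .\tag{16}$$

Apply (16) to differences and difference quotients of $U$. It follows that $U$ is smooth in $\omega$ on $\{d>0\}$, after a change on a null set.

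The operator $P(\omega)$ is quadratic in $\omega$. Its first $\omega$-derivative has order one, and its second has order zero. Also $[\partial_zW]_n\lesssim d^{-1}[W]_{n+1}$. Differentiating the equation and using (16) gives, for all $i$ and $n$,

$$[\partial_\omega^iU]_n\lesssim d^{-i-\epsilon}\langle\omega\rangle^{-n}.\tag{17}$$

### 7.2 Fourier inversion

Consider the region $z\ge\frac14$, and put $\alpha=(j-p-s+\frac12)_+$. Up to a constant, the Fourier transform of $\mathcal K^pT^{p'}\partial_z^j\nabla^l\tilde\psi$ is $W=k^p\omega^{p'}\partial_z^j\nabla^lU$. Since $|k|\lesssim(\langle\omega\rangle+|m|)\rho_H$, (17) gives

$$|\partial_\omega^iW|\lesssim d^{-i-\epsilon}\langle\omega\rangle^{-2}(1-z+d)^{-\alpha}.$$

Decompose smoothly into pieces on which $d\asymp\delta$, for dyadic $\delta\le1$, and integrate by parts twice. Each piece contributes at most

$$C\,\delta^{1-\epsilon}(1+\delta\tau)^{-2}(1-z+\delta)^{-\alpha}.$$

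Summing proves (2) when $\alpha\le\frac12$ or $1-z\ge\langle\tau\rangle^{-1}$.

In the remaining case, $\alpha\ge\frac32$ and $1-z<\langle\tau\rangle^{-1}$. We use induction on $\alpha$. The estimate with $p+1$ in place of $p$ gives the bound $\langle\tau'\rangle^{\alpha-2+\epsilon}$ for $0\le\tau'\le\tau$. Integrating along $\mathcal K$ from $\tau'=0$ gives $\langle\tau\rangle^{\alpha-1+\epsilon}$, as required.

The region $z\le\frac14$ is identical, with $z$, $T$, $-s$ in place of $1-z$, $\mathcal K$, $s$. Finite-time estimates cover $0\le\tau\le1$. Thus $\psi\in\mathcal O(-s,s)$.

### 7.3 The horizon estimate for $s=1$

We first improve the bound near infinity with an $r^p$-type multiplier [DR]. We claim that

$$\|U_\ell\|_{L^2(dz)}\le\lambda^C\big([U_\ell]_1+\sup|f_\ell|\big).\tag{18}$$

This is immediate if $\lambda|\omega|\ge c$, for a small fixed $c$. Otherwise let $w$ be $U_\ell$ times a cutoff that is supported in $z\le c/\lambda$ and equals $1$ for $z\le c/(2\lambda)$. By (3) and (5),

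$$\operatorname{Re}\int Pw\;z\bar w'\,dz\ge\big(\tfrac52-Cc\big)\|zw'\|_{L^2}^2+\tfrac12\big(\ell(\ell+1)-2\big)\|w\|_{L^2}^2-Cc\|w\|_{L^2}\|zw'\|_{L^2}.$$

Since $\ell\ge1$, Hardy's inequality $\|w\|_{L^2}\le2\|zw'\|_{L^2}$ gives $\|w\|_{L^2}\lesssim\|Pw\|_{L^2}$. This proves (18).

Interpolate between (18) and (17), with $n$ large, on intervals of length comparable to $\rho_I$. For $z\le\frac14$ we obtain

$$\rho_I^{j+1/2}\|\partial_z^jU\|_{H^n(S^2)}\lesssim d^{-\epsilon}\langle\omega\rangle^{-n}.$$

Thus $[\partial_zU]_n\lesssim\sigma_H^{-1}d^{-\epsilon}\langle\omega\rangle^{-n}$. Repeating the proof of (17) gives

$$[\partial_\omega^iU]_n\lesssim\sigma_H^{-1}d^{1-i-\epsilon}\langle\omega\rangle^{-n},\qquad i\ge1.\tag{19}$$

At $r=r_+$, the equation reads

$$(2i\omega r_+-\mathcal A(\omega))u=ze^{2i\omega h}f+2ik\,\partial_ru .$$

The operator on the left is normal. Its spectrum stays uniformly away from zero: use (3) for small $\omega$, and the imaginary part otherwise. Its inverse is therefore smooth in $\omega$, with polynomial bounds on Sobolev spaces.

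At the horizon $\rho_H\asymp\sigma_H\ge d$. Hence (17) and (19) give, at $r=r_+$,

$$\|\partial_\omega^iU\|_{H^n(S^2)}\lesssim d^{\frac12-i-\epsilon}\langle\omega\rangle^{-n},\qquad i\ge1 .$$

So the distribution $\partial_\omega U$ is an integrable function plus possible point masses at $\omega=0$ and $k=0$. The dyadic argument shows that, on the horizon, $\tau\tilde\psi$ is a trigonometric polynomial in $\tau$ plus $O(\langle\tau\rangle^{-1/2+\epsilon})$, in every $H^n(S^2)$. The polynomial vanishes because $\tilde\psi=0$ for $\tau<0$. Applying this also to the solutions $T^p\psi$ proves the horizon estimate.

### 7.4 The extremal case

Take data for $a=\pm1$. Restrict them to the smaller slices $\mathcal S$ of sub-extremal parameters $a_n\to a$. The corresponding solutions satisfy the estimates above with uniform constants. In particular, all their derivatives are bounded on compact time intervals, up to both boundaries.

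A subsequence converges to a smooth solution of the extremal equation with the given data. By uniqueness, the limit is $\psi$. All the estimates pass to the limit. ∎

## 8. Proof of Theorem 2

Theorem 1 gives the statements about $\psi_{\pm1}$. It remains to treat $\psi_0$.

The classes $\mathcal O(\alpha,\beta)$ increase with each index and obey the following rules:

- $\nabla$ and multiplication by smooth functions of $(z,\cos\theta)$ preserve them.
- $\partial_z$ raises both indices by one.
- $\mathcal K$ lowers $\alpha$ by one. So does multiplication by $1-z$, $1-r_\pm z$ or $1-a^2z$, since these factors lie in $[0,2(1-z)]$.
- $T$ and multiplication by $z$ lower $\beta$ by one.

Introduce the vector fields

$$\underline L=-\partial_r=z^2\partial_z+2(1+2z)T,\qquad \mathcal L_\pm=\partial_\theta\pm i\Big(\frac Z{\sin\theta}+a\sin\theta\,T\Big),$$

$$L=\Delta\partial_r+2(r^2+a^2)T+2aZ=-z^2\Delta\,\partial_z+2\mathcal K+4r_-(1-r_+z)T .$$

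Note that $z^2\Delta=(1-r_+z)(1-r_-z)$. In our variables the Maxwell equations [C, §69] are

$$\mathcal L_+\psi_0=\zeta^2(\underline L+2z)\frac{\psi_1}\zeta,\qquad \mathcal L_-\psi_0=\zeta^2(L+2-2a^2z)\frac{\psi_{-1}}\zeta,$$

$$L\psi_0=\zeta^2(\mathcal L_-+\cot\theta)\frac{\psi_1}\zeta,\qquad \underline L\psi_0=\zeta^2(\mathcal L_++\cot\theta)\frac{\psi_{-1}}\zeta .$$

Apart from their $T$ terms, the angular operators here are the smooth spin-raising and spin-lowering operators.

By the rules above, $\mathcal L_\pm\psi_0$, $z^2L\psi_0$ and $z^2\Delta\underline L\psi_0$ lie in $\mathcal O(0,0)$. The identity

$$2|\zeta|^2T=z^2\big(L+\Delta\underline L+ia\sin\theta\,(\mathcal L_+-\mathcal L_-)\big)$$

gives $T\psi_0\in\mathcal O(0,0)$, and hence $\nabla\psi_0\in\mathcal O(0,0)$. Therefore $\psi_0$ minus its spherical mean lies in $\mathcal O(0,0)$.

The self-dual part of $F$ is closed, so its integral over a sphere of constant $(\tau,r)$ is independent of the sphere. In components, and suitably normalized, this integral is

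$$Q=\frac1{4\pi}\int_{S^2}\Big(\frac{1+a^2z^2}{\zeta^2}\,\psi_0+\frac{ia\sin\theta}{2\zeta}\,z^2(\psi_1-\Delta\psi_{-1})\Big)d\Omega .$$

The coefficient of $\psi_0$ has spherical mean $1$. Both $z^2\psi_1$ and $z^2\Delta\psi_{-1}$ lie in $\mathcal O(0,0)$. So the mean of $\psi_0-Q$ lies in $\mathcal O(0,0)$, and thus $\psi_0-Q\in\mathcal O(0,0)$.

By (2), every $\phi\in\mathcal O(0,0)$ satisfies

$$\int_{\mathcal S}|\phi|^2\,dz\,d\Omega\le C\mathcal D_N^2\langle\tau\rangle^{-2+\epsilon}.\tag{20}$$

Applying this to $z\psi_1$, $\psi_0-Q$ and $(1-z)\psi_{-1}$ proves the energy estimates. The pointwise estimates follow from (2) and the horizon estimate of Theorem 1. ∎

**Comparison with the norms of [BT].** The quantities $r^3\alpha$, $\hat\rho-i\hat\sigma$ and $r\underline\alpha$ of [BT] correspond to $\psi_1$, $\psi_0$ and $\psi_{-1}$, up to smooth nonvanishing factors. Their time function differs from $\tau$ by a smooth function of $z$. Their null frame is $e_3=\underline L$, $e_4=z^2|\zeta|^{-2}L$. We read their $\underline{\mathfrak T}(r\underline\alpha)$ as $r\underline{\mathfrak T}(\underline\alpha)$, in agreement with their formula for $\Phi^{[-1]}$.

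By the rules above, each term in their degenerate energies of $F-F_Q$, at any order, is controlled by (20). Their three conjectured horizon estimates follow from the bound $\tau^{-3/2+\epsilon}$ for $\psi_1$, and from (2) applied to $\underline L\psi_1$ and $(L+2-2a^2z)\psi_{-1}$. Thus [BT, Conjecture 5.6] holds with $\mathcal D_N^2$ as the data quantity, for all azimuthal modes at once, and with energy decay $\tau^{-2+\epsilon}$.
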